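\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bx}{\mathbf{x}}

\title{Nearly quadratic Ruzsa--Szemer\'edi graphs\\ with almost linear induced matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct graphs on $n$ vertices which decompose into $n^{1-o(1)}$ induced matchings, each of size $n/2^{(\log^* n)^{O(1)}}$. Consequently, any power saving in the induced matching theorem of Ruzsa and Szemer\'edi requires tower-type bounds.
\end{abstract}

\section{Introduction}

Szemer\'edi's regularity lemma \cite{Sz} is the source of many results in extremal combinatorics, and it passes its tower-type bounds on to them. For the lemma itself these bounds cannot be avoided. This was proved by Gowers \cite{Go}, and Fox and Lov\'asz \cite{FL} found the order of the tower height for one version of the lemma. Whether a given application needs such bounds is a separate question. It is still open for one of the first applications, the induced matching theorem of Ruzsa and Szemer\'edi \cite{RS}, which implies Roth's theorem on three-term arithmetic progressions.

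A matching in a graph is \emph{induced} if no other edge of the graph joins two of its vertices. A graph is an \emph{$(r,t)$-RS graph} if its edge set can be partitioned into $t$ induced matchings of size $r$. The induced matching theorem reads as follows.

\begin{theorem}\label{imt}
For each $\epsilon>0$ there is a least $N(\epsilon)$ such that every $(r,t)$-RS graph on $n$ vertices with $r\ge\epsilon n$ and $t\ge \epsilon n$ has $n\le N(\epsilon)$.
\end{theorem}

Let $T(1)=2$ and $T(h+1)=2^{T(h)}$, and let $\log^* n$ be the least $h$ with $T(h)\ge n$. The bound of Fox \cite{Fox} in the triangle removal lemma gives $N(\epsilon)\le T(O(\log \epsilon^{-1}))$. For $r=\epsilon n$ with $\epsilon$ small and fixed, it gives $t\le n/2^{\Omega(\log^* n)}$, and nothing better is known. Fox, Huang, and Sudakov \cite{FHS} obtained $t=O(n/\log n)$ for fixed $\epsilon>1/5$.

The known constructions are far from these bounds. Using the progression-free sets of Behrend \cite{Be}, Ruzsa and Szemer\'edi obtained $t=n/3$ with $r=n/e^{O(\sqrt{\log n})}$. At the other end, Fischer, Lehman, Newman, Raskhodnikova, Rubinfeld, and Samorodnitsky \cite{F+} obtained $r=\Omega(n)$ with $t=n^{\Omega(1/\log\log n)}$; see also \cite{GKK}. In between, the same ideas give $t=n^{1-\gamma}$ with $r=n/(\log n)^{O(1/\gamma)}$, as we recall in Section \ref{simple}. We know of no published construction with $t=n^{\Omega(1)}$ and $r=n/(\log n)^{o(1)}$. It was thus conceivable that $t=n^{o(1)}$ as soon as, say, $r\ge n/\log\log n$.

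The exponent of $t$ for large matchings has also become a central question in theoretical computer science. It governs lower bounds for finding approximate matchings in a stream \cite{GKK,As} and the running time of dynamic matching algorithms \cite{BG,AKK,Pr}. Yoshida \cite{Yo} recently reached the exponent $1-o(1)$ for a weaker notion than induced matchings.

Our main result is that the exponent is $1-o(1)$ even when $n/r$ grows more slowly than every fixed iterate of the logarithm.

\begin{theorem}\label{main}
Let $n$ be sufficiently large, and let $\ell$ be an integer with $3\log^* n\le \ell\le(\log\log n)^{1/10}$. There is a bipartite $(r,t)$-RS graph on $n$ vertices with
\[r\ge 2^{-3\ell^{20}}n\qquad\text{and}\qquad t\ge n^{1-8/\ell}.\]
\end{theorem}

With $\ell=3\log^* n$ the graph has $n^{2-o(1)}$ edges, and its matchings have size $n/2^{O((\log^* n)^{20})}$. Taking $n=T(h)$ and $\ell=3h$, where $h$ is the largest integer with $3(3h)^{20}\le\log\epsilon^{-1}$, we obtain a tower-type lower bound.

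\begin{corollary}\label{tower}
There is an absolute constant $c>0$ such that, for each $\gamma>0$ and all sufficiently small $\epsilon>0$, there is an $(r,t)$-RS graph on $n\ge T(\lceil c(\log\epsilon^{-1})^{1/20}\rceil)$ vertices with $r\ge\epsilon n$ and $t\ge n^{1-\gamma}$.
\end{corollary}

Suppose, then, that Theorem \ref{imt} can be strengthened to a bound $t\le f(\epsilon)n^{1-\gamma}$ for all graphs with $r\ge\epsilon n$, where $\gamma>0$ is fixed. By the corollary, applied with $\gamma/2$, the function $f(\epsilon)$ must be at least a tower of height $(\log\epsilon^{-1})^{\Omega(1)}$. This is the shape of Fox's upper bound on $N(\epsilon)$. We stress that we do not obtain a new lower bound on $N(\epsilon)$ itself. Nor do we decide whether $t$ can be a power of $n$ when $r/n$ is constant.

Assadi, Behnezhad, Khanna, and Li \cite{ABKL} used the regularity lemma to find a $(1-o(1))$-approximate maximum matching in one pass over the edges with $n^2/(\log^* n)^{\Omega(1)}$ bits of memory. Theorem \ref{main} gives the following bound in the other direction.

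\begin{corollary}\label{stream}
Let $\epsilon=2^{-(\log^* n)^{21}}$. A one-pass streaming algorithm which finds, with probability at least $2/3$, a $(1-\epsilon)$-approximate maximum matching in every bipartite graph on $n$ vertices uses $n^{2-o(1)}$ bits of memory.
\end{corollary}

The proof starts from the framework of \cite{Be,RS,F+}, in which each matching has a label, and an edge with the wrong label is detected by a linear function of its endpoints. As in the constructions of Fox and Loh \cite{FLoh} and of Alon, Moitra, and Sudakov \cite{AMS}, we also use concentration of measure to impose conditions which almost all vertices satisfy.

We add two ingredients. The first is a randomized counter which preserves the uniform distribution exactly. It lets us deduce that a label is right on most of a large set of coordinates from the fact that it is right on most of a much smaller set, and the deduction uses only conditions which almost all vertices satisfy. After about $\log^* n$ such reductions, what remains can be checked cheaply. The second is a way of storing all these counters on top of each other, so that a vertex has barely more bits than a label.

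\medskip
\noindent {\bf Organization.} Section \ref{simple} recalls the classical construction and outlines how we change it. Section \ref{counters} introduces the counters, and Section \ref{construction} assembles them. In Section \ref{large} we find a large matching for each label. In Section \ref{proof} we show how wrong labels are detected and deduce Theorem \ref{main}. The last section contains the proof of Corollary \ref{stream} and some open problems. Logarithms are to base $2$, and $[N]=\{0,1,\ldots,N-1\}$. We have not tried to optimize the exponent $20$.

\section{The Classical Construction}\label{simple}

Take two copies of the box $[2mq]^m$. As labels, take at least $q^m/(mq^2)$ vectors $x\in[q]^m$ of the same Euclidean length. For each label $x$, at least half of the points $y$ have $y+x$ in the box. Let $M_x$ consist of the edges $(y,y+x)$ for which $x\cdot y$ lies in the most popular residue class modulo $mq^2$. If both ends of an edge $(y,y+x)$ are vertices of $M_{x'}$, then $x'\cdot x\equiv x'\cdot x'$ modulo $mq^2$. The two sides are then equal, and so $x=x'$. Hence the matchings are disjoint and induced.

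For $t$ to be close to $n$, the symbols must be long enough to absorb the margin $2m$ in the side of the box. Taking $q=m^{\Theta(1/\gamma)}$ gives $t\ge n^{1-\gamma}$ and $r=n/(\log n)^{O(1/\gamma)}$. The margin forces long symbols, and long symbols force a large modulus.

If we add $x$ to $y$ in only about $\sqrt m$ random coordinates, then a much smaller margin suffices, and the symbols can be short. But now only these few coordinates of the label get checked. To check the others, we give each coordinate a counter. The counter usually advances by the symbol in that coordinate, and with probability $1/\Lambda$ it jumps back by $\Lambda-1$ times that symbol. The coordinates which jump back are the ones we check. Any fixed linear function of the counters is concentrated, so it hardly changes along an edge whose ends are typical. It follows that the total error of a label is about $\Lambda$ times its error on the checked coordinates.

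A counter needs extra bits, whose number is polylogarithmic in $\Lambda$, so we let one counter serve a whole row of symbols. The rows to be checked are then cut into much shorter rows, and we repeat. This gives $\ell$ levels. Each level needs about as many bits as the data it checks. To avoid losing a factor $\ell$ in the exponent, we split the label into many blocks, and level $j+1$ of block $k+1$ reuses the bits of level $j$ of block $k$.

\section{Counters}\label{counters}

In this section $q,s,D,\Lambda\ge2$ are integers. Let
\[Q=8q,\qquad U=2^s,\qquad L=Q^s,\qquad W=U^4L,\]
and let $h$ be the least integer with $Q^h\ge\Lambda$. We assume that
\begin{equation}\label{assume}
Q\le U\qquad\text{and}\qquad 3hs\le D\le U.
\end{equation}
Put $g=\lfloor (D+h-2)/s\rfloor+1$. Then
\begin{equation}\label{dim}
h+g\le D/s+3h\le U.
\end{equation}

Coordinates of vectors are indexed from $0$. For an integer vector $c$, write $\langle c\rangle=\sum_u c_uQ^u$. For $c\in\mathbb{Z}^h$ and $x\in\mathbb{Z}^D$, define $c*x\in\mathbb{Z}^g$ by
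\[(c*x)_a=\sum_{e=0}^{s-1}Q^e\sum_{u+b=as+e}c_ux_b .\]
This is long multiplication with no carries between blocks of $s$ digits. It is bilinear, and
\begin{equation}\label{product}
\sum_{a\in[g]}L^a(c*x)_a=\langle c\rangle\langle x\rangle .
\end{equation}
If $x\in[q]^D$ and all entries of $c$ lie between $0$ and $C$, then
\begin{equation}\label{entry}
0\le (c*x)_a\le \frac{L-1}{Q-1}\,hC(q-1)\le hCL .
\end{equation}

A \emph{counter} is a pair $\omega=(c,v)\in[W]^h\times[W]^g$. We call $c$ its \emph{clock} and $v$ its \emph{value}. Fix $x\in[q]^D$. For $\tau\in[\Lambda]$, let $\vec\tau\in[Q]^h$ be the vector of base $Q$ digits of $\tau$, and let
\[\Gamma(\tau)=(\vec\tau,\ \vec\tau*x).\]
By \eqref{entry}, the entries of $\Gamma(\tau)$ lie between $0$ and $U^2L$. So if $B=[W-U^2L]^{h+g}$, then every element of $B+\Gamma(\tau)$ is a counter.

An \emph{$x$-tick} of a counter $\omega$ is the following random operation. Choose $\tau\in[\Lambda]$ uniformly. If $\omega-\Gamma(\tau)\notin B$, leave $\omega$ unchanged and say that the tick \emph{stalls}. Otherwise replace $\omega$ by
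\[\omega-\Gamma(\tau)+\Gamma(\tau+1\bmod\Lambda).\]
The tick is a \emph{reset} if it does not stall and $\tau=\Lambda-1$. By bilinearity, an $x$-tick never changes $v-c*x$.

\begin{lemma}\label{tick}
Apply an $x$-tick to a uniformly random counter. The resulting counter is uniformly random. Conditioned on the resulting counter, the probability of a reset is at most $1/\Lambda$. The probability of a stall is at most $1/U$.
\end{lemma}

\begin{proof}
Let $\omega'$ be the result. Put $\tau'=\tau$ if the tick stalls, and $\tau'=\tau+1\bmod\Lambda$ otherwise. The map $(\omega,\tau)\mapsto(\omega',\tau')$ fixes the stalling pairs, and for each $\beta\in B$ it permutes the pairs $(\beta+\Gamma(\tau),\tau)$ cyclically. It is therefore a bijection, and $(\omega',\tau')$ is uniform. A reset implies $\tau'=0$, which proves the first two claims. By \eqref{dim}, the probability of a stall is $1-(1-U^{-2})^{h+g}\le 1/U$.
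\end{proof}

The next lemma provides the linear functions which compare two rows at their highest differing position. It is important that the bound on these functions does not grow exponentially with $D$.

\begin{lemma}\label{potential}
There are real functions $\psi_{x,b}$ on the set of counters, for $x\in[q]^D$ and $b\in[D]$, with $|\psi_{x,b}|\le\Lambda W^3$ and with the following property. If $x,x'\in[q]^D$ agree in all positions greater than $b$, then there is a number $e$ with
\[\tfrac34(x_b-x_b')^2\le e\le\tfrac54(x_b-x'_b)^2\]
such that an $x$-tick which does not stall increases $\psi_{x,b}-\psi_{x',b}$ by $(1-\Lambda)e$ if it is a reset, and by $e$ otherwise.
\end{lemma}

\begin{proof}
Write $x=x_{\le b}+x_{>b}$, where the two vectors are supported on the positions at most $b$ and greater than $b$, respectively. Define the linear functions
\[V(c,v)=Q^{-b}\sum_{a\,:\,as\le b+h-1}L^a\,(v-c*x_{>b})_a,\qquad
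\psi_{x,b}(c,v)=2x_bV(c,v)-x_b^2\langle c\rangle .\]
For a counter $(c,v)$, the bound \eqref{entry} gives $|(v-c*x_{>b})_a|\le hWL\le W^2$. As $Q^{h-1}<\Lambda$, we get $|V|\le 2\Lambda W^2$ and $0\le\langle c\rangle\le2\Lambda W$. Hence $|\psi_{x,b}|\le 4q\Lambda W^2+2q^2\Lambda W\le\Lambda W^3$.

Since $x'_{>b}=x_{>b}$, the function $V$ is the same for $x$ and $x'$. We have $(\vec\tau*x_{\le b})_a=0$ whenever $as>b+h-1$. So \eqref{product} gives $V(\Gamma(\tau))=\tau\xi$, where $\xi=Q^{-b}\langle x_{\le b}\rangle$. Note that
\[0\le\xi-x_b\le (q-1)/(Q-1)\le1/8.\]
Therefore $(\psi_{x,b}-\psi_{x',b})(\Gamma(\tau))=\tau e$, where
\[e=2(x_b-x'_b)\xi-\bigl(x_b^2-(x'_b)^2\bigr)=(x_b-x'_b)^2+2(x_b-x'_b)(\xi-x_b).\]
The bounds on $e$ follow because $x_b-x'_b$ is an integer. The claim about ticks follows by linearity.
\end{proof}

\section{Construction}\label{construction}

Fix $n$ and $\ell$ as in Theorem \ref{main}. Since $n$ is large, so is $\ell$, and we use this without further comment. In this section we define a set of labels, a set $\Omega$ of states, and, for each label, a sequence of random moves on $\Omega$.

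\medskip
\noindent{\bf Parameters.} Let $K=\ell^2$, $Q=2^{\ell^2}$ and $q=Q/8$. Let $s_0=\lceil\log\log n\rceil$, and for $1\le j\le\ell$ let
\[s_j=\max\bigl(\ell^4,\lceil4\ell\log s_{j-1}\rceil\bigr),\qquad P_j=s_{j-1}^4,\qquad D_j=P_jP_{j+1}\cdots P_\ell,\]
\[U_j=2^{s_j},\qquad W_j=U_j^4Q^{s_j}=2^{(\ell^2+4)s_j}.\]
The sequence $s_j$ is non-increasing, so $D_j\le s_{j-1}^{4\ell}\le U_j$. If $s_{j+2}>\ell^4$, then
\[s_{j+2}\le5\ell\log s_{j+1}\le s_{j+1}/(5\ell)\le\log s_j.\]
As $\ell\ge3\log^*n$, it follows that
\begin{equation}\label{bottom}
s_{\ell-1}=s_\ell=\ell^4\qquad\text{and}\qquad P:=P_\ell=\ell^{16}.
\end{equation}
This is the reason for taking so many levels.

We next choose $P_0$, and we write $M=P_0P_1\cdots P_\ell$. Let $P_0$ be the largest square of a multiple of $W_1^{6K}$ for which $(K+\ell)(\ell^2+\ell+6)M\le(1-1/\ell)\log n$. Since $\ell\le(\log\log n)^{1/10}$, each of $\ell$, $D_1$ and $W_1^{6K}$ is $(\log n)^{o(1)}$. Thus $\sqrt{P_0}/W_1^{6K}=(\log n)^{1/2-o(1)}$, and by maximality
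\begin{equation}\label{size}
(1-2/\ell)\log n\le(K+\ell)(\ell^2+\ell+6)M\le(1-1/\ell)\log n .
\end{equation}

Let $m_0=1$ and $m_j=P_0\cdots P_{j-1}$, so that $m_jD_j=M$ for $1\le j\le\ell$. For $1\le k\le K$ put $\rho_{k,0}=\mu_{k,0}=1$, and for $1\le j\le \ell$ put
\[\rho_{k,j}=W_j^{6(K+1-k)},\qquad \mu_{k,j}=\rho_{k,j}\sqrt{m_j},\qquad
\Lambda_{k,j}=\sqrt{P_{j-1}}\;\rho_{k,j-1}/\rho_{k,j}.\]
These are integers, and $\Lambda_{k,j}\ge2$. The number $\mu_{k,j}$ will bound the expected number of resets at level $j$ of block $k$. We have
\begin{equation}\label{mu}
\Lambda_{k,j}\mu_{k,j}=P_{j-1}\mu_{k,j-1},\qquad \sqrt{m_j}\le W_j^{-6}\mu_{k,j},\qquad \mu_{k',j}\le W_j^{-6}\mu_{k,j}\quad(k'>k).
\end{equation}

A \emph{$(k,j)$-counter} is a counter with parameters $q,s_j,D_j,\Lambda_{k,j}$. Since $\log P_{j-1}\le s_{j-1}$, we have $\log\Lambda_{k,j}\le7\ell^4s_{j-1}$. Its clock therefore has $h\le7\ell^2s_{j-1}$ entries, and
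\[3\ell^2hs_j\le 21\ell^4s_{j-1}^2\le P_j\le D_j.\]
In particular \eqref{assume} holds. As $W_j$ is a power of $2$, we may regard counters as binary strings. By \eqref{dim}, a $(k,j)$-counter has at most
\begin{equation}\label{bits}
(D_j+3hs_j)(\ell^2+4)\le(\ell^2+6)D_j
\end{equation}
bits, of which $hs_j(\ell^2+4)\le D_j$ belong to the clock.

\medskip
\noindent{\bf Labels.} An \emph{array} is a function $x:[P_0]\times\cdots\times[P_\ell]\to[q]$. A \emph{line in direction $j$} is a set of $P_j$ cells which differ only in coordinate $j$. We use a product code, as introduced by Elias \cite{El}.

\begin{lemma}\label{code}
There is a set $\mathcal{C}$ of at least $q^{(1-3/\ell)M}$ arrays with the following property. For $0\le j<\ell$, if two arrays in $\mathcal C$ differ on a line in direction $j$, then they differ in at least $P_j/\ell^2$ cells of that line.
\end{lemma}

\begin{proof}
Identify $[q]$ with $\mathbb{F}_q$. The number of vectors in $\mathbb{F}_q^{P_j}$ with at most $P_j/\ell^2$ nonzero entries is at most $2^{P_j}q^{P_j/\ell^2}<q^{\lfloor3P_j/\ell^2\rfloor}$. So, with positive probability, a random system of $\lfloor3P_j/\ell^2\rfloor$ homogeneous linear equations has no nonzero solution among these vectors. Impose such a system on every line in direction $j$, for each $j<\ell$. This gives at most $3M/\ell$ equations in all.
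\end{proof}

A \emph{label} is a sequence $\bx=(x^1,\ldots,x^K)\in\mathcal{C}^K$, and $x^k$ is its $k$th \emph{block}.

For $0\le j\le\ell$, the \emph{rows of level $j$} are the $m_j$ elements of $I_j=[P_0]\times\cdots\times[P_{j-1}]$. The set $I_0$ has one element, the empty sequence. We identify $(b_j,\ldots,b_\ell)$ with the integer $b_j+P_jb_{j+1}+P_jP_{j+1}b_{j+2}+\cdots$, so that later coordinates are more significant. For an array $x$ and a row $i\in I_j$ with $j\ge1$, the entries $x(i,b_j,\ldots,b_\ell)$ then form a vector $x_i\in[q]^{D_j}$.

\medskip
\noindent{\bf States and views.} For $1\le j\le\ell+1$ let $S_j=(\ell^2+\ell+7-j)M$. A \emph{state} is a sequence $y=(y_{1-\ell},\ldots,y_K)$ of $K+\ell$ binary strings of length $S_1$. Let $\Omega$ be the set of states. Thus $\log|\Omega|$ is the middle term of \eqref{size}.

Fix a label $\bx$. From a state $y$ we derive strings $y_{k,j}$ of length $S_j$, which we call \emph{views}. Let $y_{k,1}=y_k$. For $j\le\ell$ and $k\ge1$, we read an initial segment of $y_{k,j}$ as a list of $(k,j)$-counters, one for each $i\in I_j$. By \eqref{bits} there is room for this. For $j\le \ell$ and $k<K$, the view $y_{k+1,j+1}$ is obtained from $y_{k,j}$ as follows.
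\begin{enumerate}
\item If $k\ge1$, then for each $i\in I_j$ replace the counter $(c,v)$ of row $i$ by $v-c*x_i^k$, with entries reduced modulo $W_j$, and discard the clock $c$. This discards at most $M$ bits. If $k\le0$, skip this step.
\item Keep the first $S_{j+1}=S_j-M$ bits and discard the rest.
\end{enumerate}
This defines $y_{k,j}$ for all $1\le k\le K$ and $1\le j\le\ell+1$. It is derived from the string $y_{k-j+1}$, so the $\ell+1$ views of block $k$ come from different strings of the state.

The map which sends $y_{k,j}$ to $y_{k+1,j+1}$ together with the discarded bits is a bijection. We may therefore \emph{overwrite} any view: we change the string it is derived from so that the view takes a prescribed value, while all bits discarded on the way to that view stay the same. The following properties are immediate from the definition.
\begin{enumerate}[(V1)]
\item The views of block $k$ depend on the label only through $x^1,\ldots,x^{k-1}$. For a uniformly random state they are uniform and independent. They are also independent of the bits discarded on the way to them and of the other strings of the state.
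\item An $x_i^k$-tick of the counter of row $i$ in $y_{k,j}$ does not change $y_{k+1,j+1}$. Hence it does not change any view of a later block.
\item For $k\ge1$, overwriting $H$ bits of $y_{k+1,j+1}$ changes at most $H$ counters of $y_{k,j}$, and at most $H\log W_j$ bits of $y_{k,j}$.
\end{enumerate}

The last view $y_{k,\ell+1}$ is read differently. We read an initial segment of it as a list of pairs $(c_i,v_i)\in[2^P]\times[2^Pq^P]$, one for each $i\in I_\ell$. Each pair has at most $\ell^2P=\ell^2D_\ell$ bits, so there is room. Let $X_i\in[q^P]$ be the number whose base $q$ digits are $x_i^k$. To \emph{push} row $i$ is to add $(1,X_i)$ to $(c_i,v_i)$. If the sum is out of range, the push \emph{stalls} and does nothing.

\medskip
\noindent{\bf Moves.} The \emph{$k$th move} of the label $\bx$ is the following random operation on a state. Let $J_0=I_0$. For $j=1,\ldots,\ell$ in turn, let
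\[A_j=J_{j-1}\times[P_{j-1}]\subset I_j,\]
apply an $x_i^k$-tick to the counter of each row $i\in A_j$ in $y_{k,j}$, independently, and let $J_j\subset A_j$ be the set of rows whose tick is a reset. Finally, push every row of $J_\ell$ in $y_{k,\ell+1}$.

Let $\eta=\ell^42^{-\ell^4}$. An outcome of the move is \emph{tame} if at most $\eta\mu_{k,\ell}$ pushes stall and, for each $1\le j\le\ell$, we have $|J_j|\le\ell^4\mu_{k,j}$ and at most $\eta\Lambda_{k,j}\mu_{k,j}$ ticks of level $j$ stall.

For $1\le k\le K$, $1\le j\le\ell$ and $b\in[D_j]$, let
\[\Psi_{\bx,k,j,b}(y)=\sum_{i\in I_j}\psi_{x_i^k,b}(\omega_i),\]
where $\omega_i$ is the counter of row $i$ in $y_{k,j}$, and $\psi$ is given by Lemma \ref{potential}. A state $y$ is \emph{$\bx$-typical} if each $\Psi_{\bx,k,j,b}(y)$ is within $\Lambda_{k,j}W_j^4\sqrt{m_j}$ of the average of $\Psi_{\bx,k,j,b}$ over $\Omega$.

We call $(y,z)\in\Omega\times\Omega$ an \emph{$\bx$-pair} if $y$ and $z$ are $\bx$-typical and $z$ can be obtained from $y$ by tame outcomes of the moves $1,2,\ldots,K$ of $\bx$, in this order.

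\section{Finding Large Matchings}\label{large}

Ticks preserve the uniform distribution, but pushes do not. We first show that the pushed rows are so few, and so well hidden, that the distribution hardly changes.

\begin{lemma}\label{uniform}
If the $k$th move of a label is applied to a uniformly random state, then the result is within $2^{-\ell}$ of uniform in total variation distance.
\end{lemma}

\begin{proof}
We drop the index $k$. By (V1), it suffices to consider the $\ell+1$ views of block $k$. Let $\pi$ denote the first $\ell$ of them after the move.

Condition on everything that happens at the levels less than $j$. By Lemma \ref{tick}, the new view of level $j$ is uniform. Given this view as well, the rows of $A_j$ belong to $J_j$ independently, each with a probability which is at most $1/\Lambda_j$ and depends only on the row and its new counter. Multiplying these conditional distributions, we see that $\pi$ is uniform, and that given $\pi$ the sets $J_1,\ldots,J_\ell$ are generated one after another with these same probabilities.

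Pushing a uniformly random pair in row $i$ gives a pair with density $1+\phi_i$ relative to the uniform distribution. Here $\phi_i$ is the indicator of the stalling pairs minus the indicator of the pairs which no successful push reaches. These two sets have the same density, which is at most $2\cdot2^{-P}$. Thus $\E\phi_i=0$ and $\E\phi_i^2\le a$, where $a=4\cdot2^{-P}$. The density of the $\ell+1$ new views relative to the uniform distribution is
\[f=\E\Bigl[\,\prod_{i\in J_\ell}\bigl(1+\phi_i(c_i,v_i)\bigr)\Bigm|\pi\Bigr],\]
where the expectation is over $J_\ell$.

Let $(J_j)$ and $(\widetilde J_j)$ be two copies of the sequence which are independent given $\pi$, and let $Z_j=|J_j\cap\widetilde J_j|$. Expanding $f^2$ and averaging over the pairs $(c_i,v_i)$ and over $\pi$, we get
\[\E f^2\le\E(1+a)^{Z_\ell}\le\E e^{aZ_\ell}.\]
There are $P_{j-1}Z_{j-1}$ rows of level $j$ which are ticked in both copies. Given $\pi$ and the sets of the earlier levels, they are reset in both copies independently, each with probability at most $\Lambda_j^{-2}$. Also $P_{j-1}\Lambda_j^{-2}=\rho_j^2/\rho_{j-1}^2$. So, for $0\le\lambda\le1$, the inequality $e^\lambda-1\le2\lambda$ gives
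\[\E e^{\lambda Z_j}\le\E\exp\bigl(2\lambda Z_{j-1}\rho_j^2/\rho_{j-1}^2\bigr).\]
Let $\lambda_j=2^{\ell-j}a\rho_\ell^2/\rho_j^2$. By \eqref{bottom} we have $\rho_\ell^2\le2^{13\ell^8}$ and $a=4\cdot2^{-\ell^{16}}$, so every $\lambda_j$ is at most $2^{-2\ell}$. Hence $\E e^{\lambda_jZ_j}\le\E e^{\lambda_{j-1}Z_{j-1}}$ for each $j\ge1$. As $\lambda_\ell=a$ and $Z_0=1$, we obtain $\E f^2\le e^{\lambda_0}\le1+2^{1-2\ell}$. The total variation distance is at most $\frac12\sqrt{\E f^2-1}\le2^{-\ell}$.
\end{proof}

\begin{lemma}\label{matching}
For each label $\bx$, the bipartite graph of $\bx$-pairs between two copies of $\Omega$ has a matching of size at least $|\Omega|/2$.
\end{lemma}

\begin{proof}
For a uniformly random state, $\Psi_{\bx,k,j,b}$ is a sum of $m_j$ independent terms of absolute value at most $\Lambda_{k,j}W_j^3$. By Chebyshev's inequality, the state fails to be $\bx$-typical with probability at most $\sum_{k,j}D_jW_j^{-2}\le K\ell2^{-\ell^4}$.

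Now apply the $k$th move to a uniformly random state. By Lemma \ref{tick}, \eqref{mu} and induction, $\E|A_j|\le\Lambda_{k,j}\mu_{k,j}$ and $\E|J_j|\le\mu_{k,j}$. Each tick and each push stalls with probability at most $2^{-\ell^4}$. By Markov's inequality, the outcome fails to be tame with probability at most $(2\ell+1)/\ell^4$.

Let $y$ be uniformly random, and let $z$ be the result of applying the moves $1,\ldots,K$ to it. By Lemma \ref{uniform} and the triangle inequality, every state along the way is within $K2^{-\ell}$ of uniform. So $(y,z)$ fails to be an $\bx$-pair with probability at most
\[2K\ell2^{-\ell^4}+K(2\ell+1)/\ell^4+(K+1)K2^{-\ell}\le1/4.\]
Suppose that every $\bx$-pair has its first state in $C_1$ or its second state in $C_2$. Then
\[\frac34\le\mathbb{P}(y\in C_1)+\mathbb{P}(z\in C_2)\le\frac{|C_1|+|C_2|}{|\Omega|}+K2^{-\ell},\]
so $|C_1|+|C_2|\ge|\Omega|/2$. The lemma follows from K\H{o}nig's theorem.
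\end{proof}

\section{Proof of the Main Theorem}\label{proof}

So far we have only asked that states be typical, which almost all of them are. We now add the one expensive condition for each block. Let
\[\Phi_{\bx,k}(y)=\sum_{i\in I_\ell}\bigl(2X_iv_i-X_i^2c_i\bigr),\]
where $(c_i,v_i)$ are the pairs in $y_{k,\ell+1}$, and both the view and the numbers $X_i$ are computed from $\bx$. Define the integers
\[a_k=2^{-\ell^4}\mu_{k,\ell}\qquad\text{and}\qquad N_k=2^{2\ell^{18}}\mu_{k,\ell}.\]
The following lemma is the heart of the proof. Its point is that the ratio between the two bounds depends only on $\ell$.

\begin{lemma}\label{detect}
Let $\bx\ne\bx'$ be labels, and let $k$ be the first block in which they differ. Let $(y,z)$ be an $\bx$-pair such that $y$ and $z$ are also $\bx'$-typical. Then
\[a_k\le(\Phi_{\bx,k}-\Phi_{\bx',k})(z)-(\Phi_{\bx,k}-\Phi_{\bx',k})(y)\le N_k/2 .\]
\end{lemma}

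\begin{proof}
Fix tame outcomes of the moves of $\bx$ which lead from $y$ to $z$, and let $A_j$ and $J_j$ be the sets in the $k$th move. Write $x$ and $x'$ for the $k$th blocks of the two labels. By (V1), the two labels give the same views of block $k$.

Let $(b_0,\ldots,b_\ell)$ be the largest cell in which $x$ and $x'$ differ, where later coordinates are more significant as before. Call a row $i\in I_j$ \emph{wrong} if $x$ and $x'$ differ in the cell $(i,b_j,\ldots,b_\ell)$. We prove by induction on $j$ that
\begin{equation}\label{claim}
J_j\text{ contains at least }Q^{-3j}\mu_{k,j}\text{ wrong rows.}
\end{equation}
This holds for $j=0$, since the only row of level $0$ is wrong. Let $1\le j\le\ell$, and abbreviate $\Lambda=\Lambda_{k,j}$, $\mu=\mu_{k,j}$ and $W=W_j$.

If $i\in J_{j-1}$ is wrong, then $x$ and $x'$ differ on the line $\{(i,u,b_j,\ldots,b_\ell):u\in[P_{j-1}]\}$. By Lemma \ref{code}, at least $P_{j-1}/\ell^2$ of the rows $(i,u)\in A_j$ are wrong. By the induction hypothesis and \eqref{mu}, the set $A_j$ therefore contains at least $\theta\Lambda\mu$ wrong rows, where
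\[\theta=\ell^{-2}Q^{-3(j-1)}\ge2^{-4\ell^3}.\]

Let $b\in[D_j]$ be the position $(b_j,\ldots,b_\ell)$, and let $F=\Psi_{\bx,k,j,b}-\Psi_{\bx',k,j,b}$. Since $y$ and $z$ are typical for both labels, \eqref{mu} gives
\begin{equation}\label{total}
|F(z)-F(y)|\le4\Lambda W^4\sqrt{m_j}\le4\Lambda\mu W^{-2}.
\end{equation}
We now follow $F$ through the moves. By (V2), the moves before the $k$th do not change it.

Consider the $k$th move. By the choice of the cell $(b_0,\ldots,b_\ell)$, for every $i\in I_j$ the vectors $x_i$ and $x_i'$ agree in all positions greater than $b$. Let $e_i$ be the number given by Lemma \ref{potential}. Then $\frac34\le e_i\le\frac54q^2$ if $i$ is wrong, and $e_i=0$ otherwise. If $A\subset A_j$ is the set of rows whose ticks do not stall, then the $k$th move increases $F$ by exactly
\begin{equation}\label{own}
\sum_{i\in A}e_i-\Lambda\sum_{i\in J_j}e_i .
\end{equation}

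Next consider a move $k'>k$, and let $J'_j$ be its set of resets at level $j$. This move affects the view $y_{k,j}$ only by overwriting $y_{k',j'}$, where $j'=j+k'-k$, and only if $j'\le\ell+1$. Every row which it ticks or pushes in that view begins with a row of $J'_j$. So, by \eqref{bits}, it overwrites at most $(\ell^2+6)D_j|J'_j|$ bits. By (V3) and tameness, it changes at most
\[(\log W)^\ell(\ell^2+6)D_j\,\ell^4\mu_{k',j}\]
counters of $y_{k,j}$. Changing one counter changes $F$ by at most $4\Lambda W^3$. Each of the three numbers $(\log W)^\ell\le s_j^{2\ell}$, $D_j$ and $4K(\ell^2+6)\ell^4$ is at most $U_j$, and $U_j^3\le W$. Using \eqref{mu}, we conclude that all the later moves together change $F$ by at most
\begin{equation}\label{later}
W\cdot\Lambda W^3\cdot W^{-6}\mu=\Lambda\mu W^{-2}.
\end{equation}

By \eqref{total} and \eqref{later}, the quantity \eqref{own} is at most $5\Lambda\mu W^{-2}$. By tameness, $A$ contains at least $(\theta-\eta)\Lambda\mu$ wrong rows. Hence
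\[\sum_{i\in J_j}e_i\ge\tfrac34(\theta-\eta)\mu-5W^{-2}\mu\ge\tfrac12\theta\mu .\]
So $J_j$ contains at least $2\theta\mu/(5q^2)\ge Q^{-3j}\mu$ wrong rows. This proves \eqref{claim}.

The view $y_{k,\ell+1}$ is changed only by the $k$th move. Let $X_i$ and $X'_i$ be the numbers with base $q$ digits $x_i$ and $x'_i$. A successful push of row $i$ increases $\Phi_{\bx,k}-\Phi_{\bx',k}$ by
\[X_i^2-\bigl(2X_i'X_i-(X_i')^2\bigr)=(X_i-X_i')^2.\]
This lies between $0$ and $q^{2P}$, and it is at least $1$ if $i$ is wrong. By \eqref{claim} and tameness, the total increase is at least $(Q^{-3\ell}-\eta)\mu_{k,\ell}\ge a_k$ and at most $\ell^4q^{2P}\mu_{k,\ell}\le N_k/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We define a bipartite graph between two copies of $\Omega\times\prod_{k=1}^K\mathbb{Z}_{N_k}$. Let $n'$ be the size of this set. For a label $\bx$, write
\[\Phi_\bx(y)=\bigl(\Phi_{\bx,k}(y)\bmod N_k\bigr)_{1\le k\le K}.\]
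For each pair $(y,z)$ in the matching given by Lemma \ref{matching}, and each $\alpha\in\prod_k[a_k]$, join the vertex $(y,\Phi_\bx(y)+\alpha)$ in the first copy to the vertex $(z,\Phi_\bx(z)+\alpha)$ in the second. These edges form a matching $M_\bx$, and
\[|M_\bx|\ge\frac{|\Omega|}{2}\prod_{k=1}^Ka_k=2^{-1-K(2\ell^{18}+\ell^4)}n'\ge4\cdot2^{-3\ell^{20}}n' .\]
Our graph is the union of the matchings $M_\bx$.

Suppose that both ends of the above edge of $M_\bx$ are vertices of $M_{\bx'}$ for some $\bx'\ne\bx$. Then $y$ and $z$ are $\bx'$-typical. Moreover, for each $k$, both $(\Phi_{\bx,k}-\Phi_{\bx',k})(y)+\alpha_k$ and $(\Phi_{\bx,k}-\Phi_{\bx',k})(z)+\alpha_k$ are congruent modulo $N_k$ to elements of $[a_k]$. Their difference is thus congruent to an integer of absolute value less than $a_k$. This contradicts Lemma \ref{detect}. Hence the matchings $M_\bx$ are pairwise disjoint and induced.

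By Lemma \ref{code} and \eqref{size}, their number $t$ satisfies
\[\frac{\log t}{\log n}\ge\Bigl(1-\frac2\ell\Bigr)\frac{K(1-3/\ell)(\ell^2-3)}{(K+\ell)(\ell^2+\ell+6)}\ge1-\frac8\ell .\]
Since $\mu_{k,\ell}\le m_\ell\le\log n$, we have $\sum_k\log N_k\le(\log\log n)^3$. Together with \eqref{size}, this gives $2n'\le n$. Take $\lfloor n/(2n')\rfloor\ge n/(4n')$ disjoint copies of the graph, merge the matchings with the same label, and add isolated vertices to reach $n$ vertices. Each matching now has at least $2^{-3\ell^{20}}n$ edges. Deleting edges to make the sizes equal completes the proof.
\end{proof}

\section{Concluding Remarks}

\noindent{\bf Matchings in a stream}

Corollary \ref{stream} follows from Theorem \ref{main} by the argument of Goel, Kapralov, and Khanna \cite{GKK}, which we include for completeness.

\begin{proof}[Proof of Corollary \ref{stream}]
Let $G$ be the $(r,t)$-RS graph on $v=\lfloor n/2\rfloor$ vertices given by Theorem \ref{main} with $\ell=3\log^*n$. For large $n$ we have $\epsilon\le r/(8v)$. First stream a uniformly random subgraph $H$ of $G$. Then choose one of the $t$ matchings, say $M'$, uniformly at random, and stream a new pendant edge at each of the $v-2r$ vertices of $G$ outside $M'$.

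With probability $1-o(1)$ we have $|H\cap M'|\ge3r/8$. In this case a $(1-\epsilon)$-approximate maximum matching has at least $v-2r+r/4$ edges. At most $v-2r$ of them meet a vertex of $G$ outside $M'$. Since $M'$ is induced, at least $r/4$ of them lie in $H\cap M'$. Say that the algorithm \emph{succeeds} if it outputs a matching of the streamed graph with at least $r/4$ edges in $M'$. We can fix its random bits so that it succeeds for at least half of the pairs $(H,M')$.

Then at least a quarter of the $2^{rt}$ graphs $H$ are such that the algorithm succeeds for at least $t/4$ choices of $M'$. For such an $H$, the memory contents after reading $H$, together with the set of successful choices, determine at least $rt/16$ edges of $H$. So each memory content arises from at most $2^t2^{rt-rt/16}$ such graphs. The algorithm therefore uses at least $rt/16-t-2=n^{2-o(1)}$ bits.
\end{proof}

\noindent{\bf Two open problems}

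Our construction loses a factor in $r$ at each level, because the code in Lemma \ref{code} spreads an error over only a small fraction of a line. It also loses a factor for each block. The numbers of levels and blocks both grow with $n$, although extremely slowly. It would be very interesting to decide whether $t=n^{\Omega(1)}$ is possible with $r=\Omega(n)$. Corollary \ref{tower} shows that a negative answer must come with tower-type bounds.

On the other side, our $t$ falls short of $n$ by a factor $n^{\Theta(1/\ell)}$. Reducing this factor to $2^{(\log^* n)^{O(1)}}$, with matchings of the same size, would show that Theorem \ref{imt} and the triangle removal lemma themselves require tower-type bounds. We do not see how to do this.

\end{document}
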